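\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\s}[1]{\mathscr{#1}}
\newcommand{\Oh}{\widehat{\mathscr{O}}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{An index theorem for the geometric Sen operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geometric Sen operator of a $p$-adic Lie tower of smooth rigid spaces governs its $\ell$-adic cohomology for $\ell\neq p$, through a formula of Poincar\'e--Hopf type valid in any dimension. For compact Shimura varieties, exceptional types included, we deduce that the cohomology of the tower equidistributes along the Hodge--Tate period map, and we compute the limit measure.
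\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime number and $C$ a complete algebraically closed extension of $\bb{Q}_p$. Extending a construction of Pan for curves \cite{Pan}, Rodr\'iguez Camargo \cite{RC1} has attached a \emph{geometric Sen operator} to every $p$-adic Lie tower over a smooth rigid space, and has used it to study $p$-adic completed cohomology \cite{RC2}. Arithmetic Sen theory has a second side, which concerns wild ramification \cite{Sen}. In this paper we show that the geometric Sen operator is the phase of the wildly ramified $\ell$-adic sheaves of the tower, and that its zeros count their cohomology. Our motivation is to locate the cohomology of a Shimura variety with deep level at $p$ in terms of the Hodge--Tate period map.

Let $X$ be a separated smooth rigid space over $C$ of pure dimension $d$. Let $G$ be a compact $p$-adic Lie group and $\widetilde X\to X$ a pro-\'etale $G$-torsor. Choose a uniform open normal subgroup $\exp(\f L)\subset G$ and put $G_n=\exp(p^n\f L)$. For an open $U\subset X$ we write $\widetilde U$ for its preimage in $\widetilde X$, and $U_n=\widetilde U/G_n$. We trivialize Tate twists once and for all. The geometric Sen operator \cite[Theorem 1.0.4]{RC1} is then a linear map
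\[
(\Lie G)^\vee\longrightarrow H^0(\widetilde X,\Omega^1_X\otimes\Oh),\qquad \xi\longmapsto s_\xi .
\]
We choose its sign so that the Kummer tower of a unit $T$ has $s_1=dT/T$.

Let $\ell\neq p$ be a prime, $\Lambda=\overline{\bb F}_\ell$, and $\psi:\bb Q_p/\bb Z_p\to\Lambda^\times$ an injective character. For $\xi\in\f L^\vee$ and $n\geq 2k$, the character
\[
G_{n-k}/G_n\to\Lambda^\times,\qquad g\mapsto\psi(p^{-n}\xi(\log g))
\]
defines a rank one local system $\s L_{\xi,n}$ on $X_{n-k}$. These sheaves account for all the cohomology of the tower:
\begin{equation}\label{eqFourier}
H^i(U_n,\Lambda)=\bigoplus_{\xi\in\f L^\vee/p^k}H^i(U_{n-k},\s L_{\xi,n}).
\end{equation}
To state the main theorem we need a way of counting the zeros of $s_\xi$.

\begin{definition}
Let $W\subset X$ be an affinoid open and $\partial W$ its Berkovich boundary. Suppose that $s_\xi$ has no zero over $\partial W$. On some finite \'etale cover $W'\to W$ one can closely approximate $s_\xi$ by an ordinary $1$-form, which has finitely many zeros. The \emph{index} $\ind(W,s_\xi)$ is their number, counted with multiplicity and divided by the degree of $W'\to W$. See \S\ref{ssIndex} for the details.
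\end{definition}

\begin{theo}[Theorem \ref{TheoMain}]\label{TheoIntroMain}
Let $W\subset X$ be an affinoid open and let $\xi\in\f L^\vee$ be such that $s_\xi$ has no zero over $\partial W$. For all large $k$ there is $n_0$, independent of $\ell$, such that the following hold for $n\geq n_0$.
\begin{enumerate}
\item The maps $H^i_c(W_{n-k},\s L_{\xi,n})\to H^i(W_{n-k},\s L_{\xi,n})$ are isomorphisms, and both sides vanish for $i\neq d$.
\item We have
\[
\dim H^d(W_{n-k},\s L_{\xi,n})=[G:G_{n-k}]\cdot\ind(W,s_\xi).
\]
\end{enumerate}
\end{theo}

The torsor is arbitrary. It need not be perfectoid, nor descend to a discretely valued field. Integrating over $\xi$ gives a non-archimedean counterpart of L\"uck's approximation theorem \cite{Luck}. We write $b_i$ for $\overline{\bb Q}_\ell$-Betti numbers and $d\xi$ for the Haar probability measure on $\f L^\vee$.

\begin{cor}[Corollary \ref{CorLimit}]\label{CorIntroLimit}
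Suppose that $X$ is projective and that, for almost every $\xi$, the section $s_\xi$ has no zero over $\partial W$. Then $b_i(W_n)=o([G:G_n])$ for $i\neq d$, and
\[
\lim_{n\to\infty}\frac{b_d(W_n)}{[G:G_n]}=\int_{\f L^\vee}\ind(W,s_\xi)\,d\xi .
\]
\end{cor}

We now take $C=\bb C_p$. Let $X$ be a compact Shimura variety of neat level $K^pK_p$ for a group $\mathbf G$. To simplify the notation, we assume that the centre of $\mathbf G$ has the same split rank over $\bb Q$ and over $\bb R$; this holds for all adjoint data and all data of Hodge type. The tower at $p$ is then a torsor under $G=K_p$. Let $\pi:\widetilde X\to\Fl$ be the Hodge--Tate period map to the flag variety.

Through the Killing form, $\xi\in\f L^\vee$ defines an element of $\Lie\mathbf G^{\mathrm{ad}}$, hence a vector field $v_\xi$ on $\Fl$. We call $\xi$ \emph{regular} if this element is regular semisimple. In that case the zero set $\Fl^\xi$ of $v_\xi$ consists of $\chi(\Fl)$ simple zeros. Define a probability measure on $\Fl(C)$ by
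\[
\nu(V)=\int_{\f L^\vee}\frac{\#(\Fl^\xi\cap V)}{\chi(\Fl)}\,d\xi .
\]

\begin{theo}[Theorem \ref{TheoShimura}]\label{TheoIntroShimura}
Let $V\subset\Fl$ be any quasi-compact open. For $n\gg0$ let $U_n\subset X_n$ be the open whose preimage in $\widetilde X$ is $\pi^{-1}(V)$.
\begin{enumerate}
\item Let $\xi$ be regular. For $k\gg0$, $n\geq n_0(k)$ and every $\ell\neq p$, the cohomology of $\s L_{\xi,n}$ on $U_{n-k}$ is concentrated in degree $d$, and
\[
\dim H^d(U_{n-k},\s L_{\xi,n})=\frac{\#(\Fl^\xi\cap V)}{\chi(\Fl)}\,|\chi(X_{n-k})| .
\]
\item As $n\to\infty$, the ratio $b_i(U_n)/|\chi(X_n)|$ tends to $\nu(V)$ for $i=d$ and to $0$ for $i\neq d$.
\end{enumerate}
\end{theo}

Thus each fixed point of $\xi$ carries exactly the same share of the cohomology. In the limit, the cohomology lives over the points of $\Fl$ that are fixed by a maximal torus of $\mathbf G_{\bb Q_p}$.

\begin{remark}
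Theorem \ref{TheoIntroMain} is false without the hypothesis on the boundary, as the trivial torsor shows. We do not prove that the limits in Corollary \ref{CorIntroLimit} exist for an arbitrary affinoid, and we do not treat towers with logarithmic ramification.
\end{remark}

Let us compare these statements with earlier work. On rigid curves, Euler characteristics of wildly ramified sheaves are given by the Swan conductor formula of Huber \cite{HubSwan}; see also Ramero \cite{Ram2}. In characteristic $p$, Kato \cite{Kato} expressed the Euler characteristic of a clean rank one sheaf as a top Chern class. He \cite{He} related the geometric Sen operator to the perfectoidness of the stalks of a tower. For modular curves and Lubin--Tate spaces, the cohomology carried by small affinoids around CM points has been computed from explicit equations \cite{Wei,BW,IT}. Those results are finer than Theorem \ref{TheoIntroShimura} where they apply, whereas our argument uses no moduli interpretation. The vanishing in Theorem \ref{TheoIntroShimura} is of the same nature as that of \cite{CS} and \cite{LP}, where genericity is imposed on Hecke eigenvalues and on infinitesimal characters respectively.

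We sketch the proof, starting with the Kummer tower of the torus. Here $\s L_{\xi,n}$ is the Kummer sheaf of $T^{\xi/p^n}$. On a small disc $T=T_0e^t$ it becomes the sheaf ``$\exp(p^{-n}\xi t)$'' studied by Ramero \cite{Ram1}, which has no cohomology as soon as it is non-trivial. We deduce from the decompletion theorem of \cite{RC1} that every tower behaves in this way on small discs, with $\xi\,dT/T$ replaced by $s_\xi$. The cohomology therefore localizes near the zeros of $s_\xi$.

These zeros cannot be analyzed one by one, because $s_\xi$ lives at infinite level and has no derivative. Instead, we deform the sheaf, without changing the dimension of its cohomology, until it is the exponential of a Morse function. The method is a rigid analytic form of stationary phase \cite{Lau}. Detecting wild ramification by linear characters on small neighbourhoods is an idea of Abbes and Saito \cite{AS}, and the use of a generic additive twist comes from Katz and Laumon \cite{KL}.

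\subsection*{An overview of the paper}
In \S\ref{sPhase} we prove an index formula for sheaves on affinoids that admit a phase; this section does not use Sen theory. In \S\ref{ssLinear} we linearize a tower on small discs. In \S\ref{ssMain} and \S\ref{ssLimit} we prove Theorem \ref{TheoIntroMain} and Corollary \ref{CorIntroLimit}. Shimura varieties are treated in \S\ref{sShimura}.

\section{Stationary phase on affinoids}\label{sPhase}

\subsection{Recollections}\label{ssRecall}
We use the \'etale cohomology of \cite{Hub}. Each $\Lambda$-sheaf below is defined over a finite subfield of $\Lambda$. Unless we say otherwise, points are of rank one, and topological notions refer to the Berkovich space. A \emph{geometric point} is a point with values in a complete algebraically closed extension $C'$ of $C$. We write $\bb B$ for the closed unit disc, viewed as an additive group, and $\|\cdot\|$ for supremum norms.

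A point of an affinoid $W$ is \emph{inner} if it specializes to a closed point of the canonical reduction. The other points form the compact set $\partial W$. We recall the following facts from \cite[\S2.5]{Ber}.
\begin{itemize}
\item A point of an affinoid subdomain $U\subset W$ is inner in $U$ if and only if it is inner in $W$ and lies in the topological interior of $U$. For an affinoid open in a proper space, the inner points are those of the topological interior.
\item The boundary of a finite cover of $W$ is the preimage of $\partial W$.
\item A morphism of affinoids with empty relative boundary is finite.
\end{itemize}

The logarithm makes the open unit disc around $1$ an \'etale $\mu_{p^\infty}$-torsor over $\bb A^1$. Pushing it out along $\psi$ and pulling back along a function $F$, we obtain a rank one local system $\s E(F)$; cf.\ \cite{Ram1}.

\begin{lem}\label{LemE}
The sheaves $\s E(F)$ have the following properties.
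\begin{enumerate}
\item $\s E(F+F')=\s E(F)\otimes\s E(F')$, and $\s E(F)$ is trivial if $\|F\|\leq|p|^2$.
\item If $\|u-1\|<1$, then $\s E(p^{-b}\log u)$ is the Kummer sheaf of $u^{1/p^b}$.
\item If $\s E(F)$ is trivial on $\bb B_{C'}$, then $\|dF/dt\|<1$.
\item On $\bb B_{C'}$, the sheaf $\s E(ct)$ is trivial if $|c|<|p|^{1/(p-1)}$, and has no cohomology otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
Parts (1) and (2) follow from the definition and the convergence of the exponential. Since $\psi$ is injective, $\s E(F)$ is trivial exactly when $F=\log u$ with $\|u-1\|<1$. This gives (3), and shows that $\s E(ct)$ is trivial exactly when $|c|<|p|^{1/(p-1)}$. The connected components of the torsor defining $\s E(ct)$ are closed discs. Their cohomology is $\Lambda$ in degree $0$, and contains no non-trivial character of the deck group. This proves (4).
\end{proof}

\subsection{The index of a section}\label{ssIndex}
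Let $W$ be a smooth affinoid of pure dimension $d$, and $E$ a vector bundle of rank $d$ on $W$ with a continuous norm. If $\omega\in E(W)$ has no zero on $\partial W$, its zero scheme is an affinoid without boundary, so it is finite. Let $\mu(\omega)$ be its length.

Suppose that $|\omega'-\omega|<|\omega|$ on $\partial W$. The zero scheme of $\omega+t(\omega'-\omega)$ in $W\times\bb B$ lies over inner points of $W$, so it is finite over $\bb B$. It is a local complete intersection, hence flat over $\bb B$. Thus $\mu(\omega')=\mu(\omega)$.

By a \emph{completed section} of $E$ we mean a section $s$ of $E\otimes\Oh$ on a torsor $W^\dagger\to W$ under a profinite group. After refining the torsor we can assume that $W^\dagger$ is affinoid perfectoid, so that sections of finite level are dense; see Lemmas 4.6 and 4.10 and the proof of Proposition 4.8 in \cite{Sch13}. Suppose that $s$ has no zero over $\partial W$. Choose a finite level $W'$ of $W^\dagger$ and $\omega\in E(W')$ with $|\omega-s|<|s|$ over $\partial W$, and put
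\[
\ind(W,s)=\mu(\omega)/\deg(W'/W).
\]
By the previous paragraph this does not depend on the choices. Taking sufficiently close approximations gives the following properties.
\begin{itemize}
\item[(I1)] If $|s'-s|<|s|$ over $\partial W$, then $\ind(W,s')=\ind(W,s)$.
\item[(I2)] Let $W^1,\dots,W^e\subset W$ be disjoint affinoid subdomains. If every zero of $s$ lies over an inner point of some $W^i$, then $\ind(W,s)=\sum_i\ind(W^i,s)$.
\item[(I3)] The index is preserved by any isomorphism $E\otimes\Oh\cong E'\otimes\Oh$ on $W^\dagger$.
\end{itemize}

\subsection{Frames and phases}
Let $U$ be a quasi-compact separated smooth rigid space. A \emph{frame} on $U$ is a finite family of vector fields $v_i$ that generate the tangent bundle and whose flows $\exp(tv_i)$ define actions of $\bb B$ on $U$. The flows need not commute. On an affinoid, any generating family becomes a frame after rescaling. A frame gives the norm $|\omega|=\max_i|\omega(v_i)|$ on $\Omega^1_U$. For a geometric point $x$ we write $o_{i,x}:\bb B_{C'}\to U$ for its orbit under $v_i$.

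\begin{definition}\label{DefPhase}
Let $\s L$ be a rank one local system on $U$. A completed section $s$ of $\Omega^1_U$ is a \emph{phase} of $\s L$, for a given frame, if the following hold.
\begin{itemize}
\item[(P0)] There are a finite affinoid cover $\{U^\alpha\}$ of $U$ and $1$-forms $\omega_\alpha$ on $U^\alpha$ with $\|s-\omega_\alpha\|\leq|p|^2$. In particular, the value $s(v_i)(x)$ at a geometric point of $U$ is defined up to an error of norm $\leq|p|^2$.
\item[(P1)] For all $i$ and $x$ we have $o_{i,x}^*\s L\cong\s E(s(v_i)(x)\,t)$.
\item[(P2)] If $x$ and $x'$ lie on one orbit, then $|s(v_l)(x')-s(v_l)(x)|<1$ for all $l$.
\end{itemize}
\end{definition}

We use the same notions on $U\times T$, where $T$ is a smooth affinoid, with vector fields and forms relative to $T$. We write $f$ for the projection to $T$.

\begin{lem}\label{LemExcision}
Let $s$ be a phase of $\s L$ on $U\times T$, and let $Y=\{|s|\geq1\}$. Then $Rf_*(\s L|_Y)=0$. Moreover, for $R\in|C^\times|$ with $R\geq1$, restriction to $\{|s|\leq R\}$ does not change $Rf_*\s L$.
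\end{lem}
\begin{proof}
By (P0) and (P2), the sets $Y^i=\{|s(v_i)|\geq1\}$ and $\{|s|\leq R\}$ are quasi-compact opens that are stable under all the flows. By Mayer--Vietoris, it is enough to prove $Rf_*(\s L|_{Y'})=0$ for a quasi-compact open $Y'\subset Y^i$ stable under $v_i$.

Let $a,q:\bb B\times Y'\to Y'$ be the action and the projection. The map $a$ is isomorphic to $q$ as a space over $Y'$, so $Ra_*a^*\s L=\s L$. The cohomology sheaves of $Rq_*a^*\s L$ are overconvergent \cite[Proposition 8.2.3]{Hub}. Their stalks at geometric points vanish by (P1) and Lemma \ref{LemE}(4). Since $fa=fq$, we get $Rf_*\s L=Rf_*Rq_*a^*\s L=0$ on $Y'$.
\end{proof}

\begin{prop}\label{PropConstancy}
Let $W$ be a smooth affinoid of pure dimension $d$, let $T$ be connected, and let $s$ be a phase of $\s L$ on $W\times T$. Suppose that $\{|s|\leq1\}\subset W'\times T$ for a quasi-compact open $W'\subset W$ disjoint from $\partial W$. Then, for $a\in T(C)$, we have $R\Gamma_c(W,\s L_a)=R\Gamma(W,\s L_a)$. This complex is concentrated in degree $d$, and its dimension does not depend on $a$.
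\end{prop}
\begin{proof}
Let $i:Z\to W\times T$ be the closed complement of $Y$ in the adic space. It is contained in $W'\times T$. On each connected affinoid of $W'$, a power-bounded function of $W$ is the sum of a constant and a topologically nilpotent function. Hence $Z$ remains closed in the universal compactification of $W\times T$ over $T$, and $Rf_!i_*=Rf_*i_*$. By Lemma \ref{LemExcision}, the composite
\[
Rf_!\,i_*Ri^!\s L\longrightarrow Rf_!\s L\longrightarrow Rf_*\s L
\]
is an isomorphism. So $R^qf_*\s L$ is a direct summand of $R^qf_!\s L$, which is constructible \cite[Theorem 6.2.2]{Hub}. It is also overconvergent, and therefore locally constant \cite[Lemma 2.7.11]{Hub}.

Artin vanishing for affinoids \cite[Theorem 7.3]{BM} gives $H^q(W,\s L_a)=0$ for $q>d$. By Poincar\'e duality, $H^q_c(W,\s L_a)=0$ for $q<d$. We have shown that $H^q_c\to H^q$ is surjective. The same holds for the dual sheaf, which has phase $-s$, so by duality this map is bijective.
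\end{proof}

\subsection{The index formula}
We first treat the exponential of a Morse function.

\begin{lem}\label{LemMorse}
Let $F$ be a function on a smooth affinoid $W$ with exactly $\mu$ critical points, all non-degenerate. For $|a|\gg0$, the total dimension of $H^*(W,\s E(aF))$ is $\mu$.
\end{lem}
\begin{proof}
Let $D\subset W$ be an affinoid subdomain containing the critical points. Choose a frame $(v_i)$, and $b\in C$ with $\{|b\,dF|\leq1\}\subset D$. For $|a|\gg0$ the frame $((b/a)v_i)$ preserves $D$. By Taylor's formula, $a\,dF$ is a phase of $\s E(aF)$ for this frame, the errors in (P1) and (P2) being $O(|b^2/a|)$. Applying Lemma \ref{LemExcision} to $W$ and to $D$, we find
\begin{equation}\label{eqShrink}
R\Gamma(W,\s E(aF))=R\Gamma(D,\s E(aF))\qquad(|a|\gg0).
\end{equation}
By the Morse lemma and the K\"unneth formula, it remains to show that the total dimension $h$ of the cohomology of $\s E(az^2)$ on a closed disc around $0$ is $1$.

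The form $z_1^2+z_2^2$ is equivalent to $zw$. By \eqref{eqShrink}, $h^2$ is then the total dimension for $\s E(azw)$ on a small bidisc. Project to the $z$-disc. By Lemma \ref{LemE}(4), and by restriction to $w=0$, the direct image is the extension by zero of the constant sheaf on an open disc. Its cohomology is one dimensional, so $h=1$.
\end{proof}

\begin{theo}\label{TheoIndex}
Let $W$ be a smooth affinoid of pure dimension $d$ with a frame $(v_i)$. Let $\s L$ be a rank one local system of $p$-power order with phase $s$. Suppose that there are functions $g_1,\dots,g_M$ on $W$ such that:
\begin{itemize}
\item[(a)] $\|g_j\circ o_{i,x}-g_j(x)-v_i(g_j)(x)\,t\|\leq|p|^2$ for all $i,j,x$, and each $dg_j$ satisfies \textup{(P2)};
\item[(b)] at every geometric point, each covector of norm $\leq|p|^{-3}$ is of the form $\sum c_j\,dg_j$ with $|c_j|<1$;
\item[(c)] $|s|>\max_j\|dg_j\|$ over $\partial W$.
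\end{itemize}
Then $R\Gamma_c(W,\s L)=R\Gamma(W,\s L)$ is concentrated in degree $d$ and has dimension $\ind(W,s)$.
\end{theo}
\begin{proof}
\emph{Step 1: twisting.} Let $T=\bb B^M$, and put $g_a=\sum a_jg_j$ for $a\in T$. By (a), $s+dg_a$ is a phase of $\s L\otimes\s E(g_a)$ on $W\times T$. By (b) we have $\max_j\|dg_j\|>1$. By (c), Proposition \ref{PropConstancy} applies with $W'=\{|s|\leq\max_j\|dg_j\|\}$. This proves everything except the formula for the dimension. Together with (I1), it also allows us to replace $(\s L,s)$ by its twist by any $a\in T(C)$.

\emph{Step 2: choice of a generic twist.} Refine the cover in (P0) so that $\s L|_{U^\alpha}$ is the Kummer sheaf of $u_\alpha^{1/p^b}$ for a unit $u_\alpha$. Let $I_\alpha\subset U^\alpha\times T$ be the zero scheme of $\omega_\alpha+dg_a$. The $dg_j$ generate $\Omega^1$, so $I_\alpha$ is empty or a smooth affinoid of dimension $M$.

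In the canonical reduction of $I_\alpha$, choose a dense open $O_\alpha$ that is a disjoint union of irreducible principal affine opens. The tube of each of these has a multiplicative supremum norm, so $|u_\alpha|$ is constant on it. For dimension reasons, we can choose $a\in T(C)$ such that, for all $\alpha$, the fibre of the reduction of $I_\alpha$ over the reduction of $a$ is finite and contained in $O_\alpha$.

Let $x\in U^\alpha$ satisfy $|s+dg_a|(x)\leq|p|^{-3}$. By (b), there is a geometric point $(x,a+c)$ of $I_\alpha$ above $x$ with all $|c_j|<1$. It specializes to one of the finitely many closed points of that fibre. Consequently:
\begin{itemize}
\item $x$ is inner in $U^\alpha$;
\item $|u_\alpha/\gamma-1|(x)<1$ for one of finitely many constants $\gamma\in C^\times$.
\end{itemize}

Now replace $(\s L,s)$ by its twist by $a$. The intersection of $\{|s|\leq|p|^{-3}\}$ with $U^\alpha$ is an affinoid. By the first property, it is open and closed in $\{|s|\leq|p|^{-3}\}$. So each connected component $D$ of $\{|s|\leq|p|^{-3}\}$ is an affinoid contained in some $U^\alpha$. The conditions $|u_\alpha/\gamma-1|<1$ are open, and any two of them are equivalent or exclusive. Hence one $\gamma$ works on all of $D$. Lemma \ref{LemE}(2) gives
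\[
\s L|_D\cong\s E(F),\qquad F=p^{-b}\log(u_\alpha/\gamma)+g_a .
\]
The flows preserve $D$, and $|s|=|p|^{-3}$ over $\partial D$. By Lemma \ref{LemExcision} and (I2), it suffices to prove that $H^*(D,\s E(F))$ has total dimension $\ind(D,s)$.

\emph{Step 3: scaling.} By (P1) and Lemma \ref{LemE}(3),
\begin{equation}\label{eqDerivative}
\|(F\circ o_{i,x})'-s(v_i)(x)\|<1 .
\end{equation}
At $t=0$ this gives $|dF-s|<1$. Thus $dF$ satisfies (P2), and $\ind(D,s)=\mu(dF)$ by (I1).

For $c$ in a small polydisc around $0$, the zero scheme of $dF+dg_c$ is smooth and finite over the polydisc, hence generically \'etale. Replacing $F$ by $F+g_c$ does not change $\s E(F)$. We can therefore assume that the critical points of $F$ are non-degenerate.

Write $F\circ o_{i,x}=\sum_lF_lt^l$. By \eqref{eqDerivative}, $|lF_l|<1$ for $l\geq2$. For $|\lambda|\geq1$ it follows that
\[
\bigl\|\lambda F(o_{i,x}(p^2t/\lambda))-\lambda F(x)-p^2v_i(F)(x)\,t\bigr\|\leq\max_{l\geq2}|p^{2l}/l|\leq|p|^3 .
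\]
Hence $\lambda\,dF$ is a phase of $\s E(\lambda F)$ for the frame $((p^2/\lambda)v_i)$, in a family over any annulus $1\leq|\lambda|\leq|\lambda_0|$. Its norm for this frame is $|p|^2|dF|$, which equals $|p|^{-1}$ on $\partial D$. By Proposition \ref{PropConstancy}, the dimension of $H^*(D,\s E(\lambda F))$ is the same for all $|\lambda|\geq1$. By Lemma \ref{LemMorse} it is $\mu(dF)$.
\end{proof}

\section{The geometric Sen operator as a phase}

We return to the notation of the introduction.

\subsection{Linearization on small discs}\label{ssLinear}
Let $W\subset X$ be an affinoid open. A \emph{pointed disc} is a morphism $f:\bb B_{C'}\to W$ together with a lift $\tilde x\in\widetilde W(C')$ of $f(0)$. Put $D_m=\{|t|\leq|p|^m\}$. A pointed disc gives a monodromy homomorphism $g:\pi_1(D_m,0)\to G$, and numbers $\beta_\xi=s_\xi(\tilde x)(f'(0))\in C'$.

\begin{prop}\label{PropLinear}
There is an integer $c\geq0$ with the following property. Fix $e\geq0$, $y\in\Oh(\widetilde W)$ and $\epsilon>0$. For all large $m$, all pointed discs and all $\xi\in\f L^\vee$:
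\begin{enumerate}
\item $g$ takes values in $G_{m-c}$;
\item for $n=m+e$, the character $\psi(p^{-n}\xi(\log g))$ defines the sheaf $\s E(p^{-n}\beta_\xi t)$ on $D_m$;
\item $|y-y(\tilde x)|<\epsilon$ on the connected component through $\tilde x$ of $D_m\times_W\widetilde W$.
\end{enumerate}
\end{prop}
\begin{proof}
All the estimates below are uniform in the pointed disc and in $\xi$. A function $\phi$ on $W$ satisfies $|\phi(f(t))-\phi(f(0))|\leq\|\phi\|\,|t|$. So for large $m$ the image $f(D_m)$ lies in one member of a given finite rational cover of $W$. By Hensel's lemma, a given finite \'etale cover of $W$ splits over $D_m$ for large $m$. We may therefore localize on $W$, and replace $(W,G)$ by $(W_r,G_r)$.

In particular, we may assume that $W$ has a toric chart $T_1,\dots,T_d$. Let $W_\infty$ be the associated perfectoid torsor under $\Gamma=\bb Z_p^d$, and put $W^\dagger=\widetilde W\times_WW_\infty$. Functions of finite level are dense in $\Oh(W^\dagger)$. This gives (3), both for $\widetilde W$ and for $W^\dagger$.

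Write $s_\xi=\sum_i\xi(\theta_i)\dlog T_i$ with $\theta_i\in\Lie G\otimes\Oh(\widetilde W)$. Choose $c_0\geq0$ such that $\|\xi(\theta_i)\|\leq|p|^{-c_0}$ for all $\xi\in\f L^\vee$.

\emph{Step 1: a consequence of decompletion.} We claim that for each $j\geq1$ there are functions $z_\xi\in\Oh(W^\dagger)$ such that, for all large $a$ and all $h=(g,\gamma)\in G_a\times p^a\Gamma$,
\begin{equation}\label{eqPotential}
\Bigl\|h z_\xi-z_\xi+\xi(\log g)-\sum_i\gamma_i\,\xi(\theta_i)\Bigr\|\leq|p|^{a+j}.
\end{equation}
After shrinking $G$, choose $\rho:G\to1+pM_N(\bb Z_p)$ with $d\rho$ injective. By \cite[Theorem 2.4.4]{RC1}, the module $(\rho\otimes\Oh(W^\dagger))^G$ has a basis on which an open subgroup of $\Gamma$ acts by the exponential of the Sen operators. By \cite[Theorem 1.0.4]{RC1}, these operators are the $d\rho(\theta_i)$. If $P\in\mathrm{GL}_N(\Oh(W^\dagger))$ is the matrix of this basis, then
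\[
hP=\Bigl(1-d\rho(\log g)+\sum_i\gamma_i\,d\rho(\theta_i)+O(p^{2a})\Bigr)P .
\]
Extend $\xi$ along $d\rho$ to a linear form $\lambda_\xi$ on $M_N(\bb Q_p)$, linearly in $\xi$. Choose an invertible matrix $P_0$ of finite level with $PP_0^{-1}$ close enough to $1$. For large $a$ the element $h$ fixes $P_0$, and $z_\xi=\lambda_\xi(PP_0^{-1})$ satisfies \eqref{eqPotential}.

\emph{Step 2: the Kummer unit.} Let $a(m)$ be the largest integer $a\leq m-2$ such that the monodromy over $D_m$ lies in $G_a$ for every pointed disc. It is non-decreasing and tends to infinity. Put $a=a(m)$, and measure $1$-forms on $D_m$ against $d\tau$, where $\tau=p^{-m}t$.

For a unit $u$ on $D_m$ let $\kappa(u):\pi_1(D_m)\to\bb Z_p$ be its Kummer character. The monodromy of $W_\infty$ is $(\kappa(T_i))_i$, and it lies in $p^{m-2}\Gamma$. The map $p^{-a}\xi(\log g)$ is a homomorphism modulo $p^a$. Since $\mathrm{Pic}(D_m)=0$, there is a unit $u$ with $u(0)=1$ and
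\begin{equation}\label{eqKummer}
\xi(\log g)\equiv p^a\kappa(u)\pmod{p^{2a}} .
\end{equation}
Put $b_i=\xi(\theta_i)(\tilde x)$, and pull \eqref{eqPotential} back to the universal pro-finite \'etale cover of $D_m$. Using (3), we see that for large $m$ the class of $p^a\kappa(u)-\sum b_i\kappa(T_i)$ in $H^1(D_m,\Oh)$ lies in the image of $p^{a+j}H^1(D_m,\Oh^+)$.

The isomorphism $H^1(D_m,\Oh)\cong\Omega^1(D_m)$ sends $\kappa(u)$ to $\dlog u$ \cite[Proposition 3.1.2]{RC1}. It sends $H^1(D_m,\Oh^+)$ to forms of norm $\leq1$. Indeed, this can be checked on the torus $|\tau|=1$, where $H^1(\Oh^+)$ modulo torsion is almost free on $\kappa(\tau)$ \cite[Lemma 5.5]{Sch13}. Finally, $\sum b_i\dlog T_i-\beta_\xi\,dt$ has norm $\leq|p|^{2m-c_0}$. For large $m$ we conclude that
\[
\|\dlog u-p^{-a}\beta_\xi\,dt\|\leq|p|^j .
\]
Integrating, and using $|p^l/l|\leq|p|$ for $l\geq1$, we obtain
\begin{equation}\label{eqLog}
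\|\log u-p^{-a}\beta_\xi t\|\leq|p|^{j+1}\qquad\text{on }D_{m+1}.
\end{equation}

\emph{Step 3: conclusion.} Take $j=3$, and suppose that $m$ is large and $m-a(m)\geq c_0+3$. By \eqref{eqLog}, $\|\log u\|\leq|p|^4$ on $D_{m+1}$, so $u$ is a $p^2$-th power there. This holds for every $\xi$, so \eqref{eqKummer} gives $a(m+1)\geq a(m)+2$. Since $a(m)$ is non-decreasing, it follows that $m-a(m)$ is bounded. This proves (1).

We prove (2) for $D_{m+1}$, so that $n=m+1+e$. Since $n-a(m)$ is bounded, we can fix $j>n-a(m)$. By \eqref{eqKummer} and Lemma \ref{LemE}(2), the character in (2) defines $\s E(p^{a-n}\log u)$. By \eqref{eqLog} and Lemma \ref{LemE}(1), this sheaf is $\s E(p^{-n}\beta_\xi t)$.
\end{proof}

\subsection{The index theorem for towers}\label{ssMain}
Functions of finite level are not known to be dense in $\Oh(\widetilde W)$ in general. The following local statement is enough for us.

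\begin{lem}\label{LemApprox}
Let $U\subset X$ be a quasi-compact open, $E$ a normed vector bundle on $U$, and $s$ a section of $E\otimes\Oh$ on $\widetilde U$. For every $\epsilon>0$ there is $r$ such that $U_r$ has a finite affinoid cover, on each member of which $s$ is within $\epsilon$ of a section of $E$.
\end{lem}
\begin{proof}
By the theorem of Ax \cite{Ax}, the value of $s$ at a point of $\widetilde U$ is defined over the completed union of the residue fields at finite level. It is therefore approximated by the value of a local section of finite level. The approximation persists on a neighbourhood, and we conclude by compactness.
\end{proof}

\begin{theo}\label{TheoMain}
Let $W\subset X$ be an affinoid open and suppose that $s_\xi$ has no zero over $\partial W$. For $k\gg0$, $n\geq n_0(k)$ and every $\ell\neq p$, the complex
\[
R\Gamma_c(W_{n-k},\s L_{\xi,n})=R\Gamma(W_{n-k},\s L_{\xi,n})
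\]
is concentrated in degree $d$ and has dimension $[G:G_{n-k}]\ind(W,s_\xi)$.
\end{theo}
\begin{proof}
Fix a frame $(v_i)$ on $W$, with norm $|\cdot|_0$. Choose functions $g_1,\dots,g_M$ whose differentials generate $\Omega^1_W$, and rescale them so that condition (b) of Theorem \ref{TheoIndex} holds for $|\cdot|_0$. Choose $e\geq0$ such that
\[
|p^{-e}s_\xi|_0>\max_j\|dg_j\|_0\qquad\text{over }\partial W .
\]
Let $k\geq e+c$, with $c$ as in Proposition \ref{PropLinear}. Let $n$ be large and put $m=n-e$.

We apply Proposition \ref{PropLinear} to the orbits of the $v_i$. By part (1), $W_{n-k}\to W$ splits over every orbit of $p^mv_i$. So for a function $\phi$ on $W_{n-k}$, the Taylor coefficients $(p^mv_i)^l\phi/l!$ are bounded by $\|\phi\|$ and tend to zero at every point. The Shilov boundary is finite, so they tend to zero uniformly. Hence $(p^mv_i)$ is a frame on $W_{n-k}$.

For this frame, $s=p^{-n}s_\xi$ has values $s(p^mv_i)=p^{-e}s_\xi(v_i)$, which do not depend on $n$. For large $n$ it is a phase of $\s L_{\xi,n}$. Indeed, (P0) follows from Lemma \ref{LemApprox}, while (P1) and (P2) are parts (2) and (3) of Proposition \ref{PropLinear}.

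The functions $p^{-m}g_j$ satisfy conditions (b) and (c) of Theorem \ref{TheoIndex} by construction. They satisfy (a) for large $n$, since the errors are $O(|p|^m)$. None of these choices depends on $\ell$. We conclude by Theorem \ref{TheoIndex}, because $\ind(W_{n-k},s)=[G:G_{n-k}]\ind(W,s_\xi)$.
\end{proof}

\begin{cor}\label{CorVanishing}
Let $U\subset X$ be a quasi-compact open such that $s_\xi$ has no zero on $\widetilde U$. Then $R\Gamma(U_{n-k},\s L_{\xi,n})=0$ for $k\gg0$ and $n\geq n_0(k)$.
\end{cor}
\begin{proof}
Apply Theorem \ref{TheoMain} to the members of a finite affinoid cover of $U$ and to their intersections. All the indices are zero.
\end{proof}

Replacing $(X,G)$ by $(X_r,G_r)$, we see that both statements also apply to opens of $X_r$.

\subsection{Limits of Betti numbers}\label{ssLimit}
We need a bound for the characters to which Theorem \ref{TheoMain} does not apply.

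\begin{lem}\label{LemBound}
Suppose that $X$ is projective, and let $U\subset X$ be a quasi-compact open. There is a constant $B$ such that $\sum_i\dim H^i(U,\s F)\leq B\rk\s F$ for every $\overline{\bb Q}_\ell$-local system $\s F$ on $X$ with finite monodromy.
\end{lem}
\begin{proof}
We use the complexity $c(A)$ of a constructible complex $A$ on $\bb P^N$, defined in \cite{SFFK}. It is the maximum, over $m\leq N$, of the total dimension of the cohomology of the pullback of $A$ along a geometric generic linear map $\bb P^m\to\bb P^N$. By \cite[\S5]{SFFK}, we have $c(A\otimes A')\leq B_N\,c(A)\,c(A')$ for a constant $B_N$.

Choose a flat model $\f X\subset\bb P^N_{\s O_C}$ of $X$ such that $U$ is the tube of an open subscheme $j:\f U\to\f X_s$ of the special fibre. Then $R\Gamma_c(U,\s F)$ is the cohomology of $j_!\overline{\bb Q}_\ell\otimes R\Psi\s F$. By Poincar\'e duality, it suffices to bound $c(R\Psi\s F)$.

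Let $\s O'$ be the strict henselization of the $\s O_C$-scheme of linear embeddings $\bb P^m\to\bb P^N$ at the generic point of its special fibre, and let $K'$ be its fraction field. The map $l:\bb P^m_{\s O'}\to\bb P^N_{\s O_C}$ is a limit of smooth maps. Smooth and proper base change identify the cohomology of $l^*R\Psi\s F$ with $R\Gamma(\bb P^m_{K'},l^*\s F)$, where $\s F$ is extended by zero. The value group of $K'$ is divisible, so its absolute Galois group is pro-$p$. The last complex is therefore a direct summand of the geometric cohomology of $\s F$ on a fixed smooth projective variety of characteristic zero. Its dimension is at most $\rk\s F$ times the number of simplices in a triangulation of that variety.
\end{proof}

\begin{cor}\label{CorLimit}
Suppose that $X$ is projective and that $s_\xi$ has no zero over $\partial W$ for almost every $\xi$. Then $b_i(W_n)/[G:G_n]$ tends to $\int\ind(W,s_\xi)\,d\xi$ for $i=d$ and to $0$ for $i\neq d$.
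\end{cor}
\begin{proof}
Lift $\psi$ to $\overline{\bb Z}_\ell^\times$. As in \eqref{eqFourier}, a finite partition of $\f L^\vee$ into balls $\xi+p^k\f L^\vee$ decomposes $R\Gamma(W_n,\overline{\bb Z}_\ell)$ for large $n$. The summand attached to a ball of volume $w$ is the cohomology on $W$ of a local system on $X$ of rank $[G:G_{n-k}]=w\,[G:G_n]$.

Call a ball \emph{good} if Theorem \ref{TheoMain} applies to $(\xi,k)$ and the index is constant on the ball. By (I1), almost every $\xi$ lies in a good ball. For large $n$, the summand of a good ball is concentrated in degree $d$ modulo $\ell$. So it is free of rank $w\,[G:G_n]\ind(W,s_\xi)$ and sits in degree $d$.

By Lemma \ref{LemBound}, any ball contributes at most $Bw\,[G:G_n]$ to the sum of the Betti numbers. In particular the index is bounded by $B$. The result follows by taking partitions in which the good balls have total volume close to $1$.
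\end{proof}

\begin{exam}
Let $X$ be a smooth closed subvariety of an abelian variety $A$, with the tower given by multiplication by $p^n$. The $s_\xi$ are the restrictions of the forms in the image of the Hodge--Tate map $(T_pA)^\vee\to H^0(A,\Omega^1_A)$, and this image spans over $C$. By Bertini's theorem, almost every $s_\xi$ has finitely many zeros on $X$. These are $C$-points, so they are inner in any affinoid that contains them. Thus Theorem \ref{TheoMain} and Corollary \ref{CorLimit} apply to \emph{every} affinoid open of $X$. This is a local form of generic vanishing \cite{GL}.
\end{exam}

\section{Equidistribution along the Hodge--Tate period map}\label{sShimura}

Let $C=\bb C_p$ and let $X$ be a compact Shimura variety as in the introduction. It is projective, with ample canonical bundle $K_X$, and $\chi(X)\neq0$. By \cite[Theorem 4.2.1]{RC2}, the dual of the geometric Sen operator identifies $T_X\otimes\Oh$ with the pullback along $\pi$ of the bundle of nilradicals $\f n^0\subset\Lie\mathbf G\otimes\s O_{\Fl}$. The Killing form identifies $(\f n^0)^\vee$ with $T_{\Fl}$. Hence there is an isomorphism
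\begin{equation}\label{eqSenShimura}
\Omega^1_X\otimes\Oh\cong\pi^*T_{\Fl},\qquad s_\xi\longmapsto\pi^*v_\xi .
\end{equation}

\subsection{Affinoid preimages}
A \emph{polydisc} in $\Fl$ will mean a closed polydisc, with equal radii in $|C^\times|$, in a translate of the big cell $\bb A^d\subset\Fl$. For Shimura varieties of Hodge type, affineness of the period map is due to Scholze \cite{Sch15}. In general we use the following theorem of Witaszek \cite{Wit}: a line bundle on a proper scheme over the ring of integers of a finite extension of $\bb Q_p$ is semiample if it is semiample on both fibres.

\begin{lem}\label{LemAffinoid}
Let $V\subset\Fl$ be a polydisc. For $r\gg0$, the open $\pi^{-1}(V)$ is the preimage of an affinoid $W\subset X_r$. The points over the topological interior of $V$ map to inner points of $W$.
\end{lem}
\begin{proof}
The big cell is the non-vanishing locus of a section of the ample bundle $\det T_{\Fl}$. So $V=\{|z_j|\leq|z_0|\text{ for all }j\}$ for suitable sections $z_0,\dots,z_N$ of a power of $\det T_{\Fl}$ without common zero. By \eqref{eqSenShimura}, they pull back to sections of $L\otimes\Oh$ for a power $L$ of $K_X$.

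Approximate them locally on some $X_r$ by Lemma \ref{LemApprox}, with error at most $|p|\max_j|z_j|$. The approximations can be taken over a finite extension of $\bb Q_p$. On a suitable normal projective model $\f X$ of $X_r$, they generate a line bundle $\s M$ extending $L$, and they glue to sections $\bar z_j$ that generate $\s M/p$. Thus $\s M$ is semiample on both fibres, hence semiample.

Let $\f X\to\f X'$ be the associated contraction. It has connected fibres and is an isomorphism on generic fibres. The maps $\f X_s\to\f X'_s$ and $\bar z:\f X_s\to\bb P^N$ have the same Stein factorization $S$, and $S\to\f X'_s$ is finite and bijective. The locus $\bar z_0\neq0$ in $S$ is affine. By Chevalley's theorem, its image in $\f X'_s$ is an affine open. The tube of this open is the required affinoid $W$.

The last assertion holds because $\widetilde X\to X_r$ is open and $X_r$ is proper.
\end{proof}

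The next lemma attaches a degree to the period map.

\begin{lem}\label{LemDegree}
There is a number $\delta$ with the following property. Let $\xi$ be regular, $y\in\Fl^\xi$, and $V$ a sufficiently small polydisc around $y$. If $W\subset X_r$ is as in Lemma \ref{LemAffinoid}, then $\ind(W,s_\xi)=\delta\,[G:G_r]$.
\end{lem}
\begin{proof}
Let $y\in\Fl(C)$ be any point, and let $z$ be coordinates on a big cell containing it. For a polydisc $V\ni y$ in this cell, put
\[
\delta(y)=\ind\bigl(W,\pi^*(z-z(y))\bigr)/[G:G_r],
\]
where $z-z(y)$ is viewed as a section of the trivial bundle. By Lemma \ref{LemAffinoid} and (I2), this is well defined and independent of $V$ and $r$.

Near $y$, any section of a rank $d$ bundle with a simple zero at $y$ is the image of $z-z(y)$ under an isomorphism of bundles. By (I2) and (I3), $\delta(y)$ does not depend on the cell. By \eqref{eqSenShimura}, it also computes the index of $s_\xi$ when $y\in\Fl^\xi$.

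Any two points $y,y'$ lie in a common big cell. Choose $V=\{|z|\leq R\}$ with $R>|z(y)|,|z(y')|$. Over $\partial W$ we have $|z|=R$, so (I1) gives $\delta(y)=\delta(y')$.
\end{proof}

\subsection{The equidistribution theorem}

\begin{theo}\label{TheoShimura}
Let $V\subset\Fl$ be a quasi-compact open and let $U_n=\pi^{-1}(V)/G_n$ for $n\gg0$.
\begin{enumerate}
\item Let $\xi$ be regular. For $k\gg0$, $n\geq n_0(k)$ and every $\ell\neq p$, the complex $R\Gamma(U_{n-k},\s L_{\xi,n})$ is concentrated in degree $d$ and has dimension
\[
\#(\Fl^\xi\cap V)\,|\chi(X_{n-k})|/\chi(\Fl).
\]
\item The ratio $b_i(U_n)/|\chi(X_n)|$ tends to $\nu(V)$ for $i=d$ and to $0$ for $i\neq d$.
\end{enumerate}
\end{theo}
\begin{proof}
Choose disjoint small polydiscs $V^y\subset V$ around the points $y\in\Fl^\xi\cap V$. Choose a quasi-compact open $Y\subset V$, on which $v_\xi$ has no zero, such that $V=Y\cup\bigcup_yV^y$. The preimages of these opens descend to some $X_r$. Let $W^y_n\subset X_n$ be the affinoid corresponding to $V^y$.

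By \eqref{eqSenShimura} and Corollary \ref{CorVanishing}, the sheaf $\s L_{\xi,n}$ has no cohomology over $Y$ or over $Y\cap V^y$. Mayer--Vietoris gives
\[
R\Gamma(U_{n-k},\s L_{\xi,n})=\bigoplus_{y\in\Fl^\xi\cap V}R\Gamma(W^y_{n-k},\s L_{\xi,n}).
\]
By Theorem \ref{TheoMain} and Lemmas \ref{LemAffinoid} and \ref{LemDegree}, each summand sits in degree $d$ and has dimension $\delta\,[G:G_{n-k}]$.

To find $\delta$, take $V=\Fl$. A rank one local system on the projective variety $X_{n-k}$ has Euler characteristic $\chi(X_{n-k})$, since $C$ has characteristic zero. Therefore $\chi(\Fl)\,\delta\,[G:G_{n-k}]=|\chi(X_{n-k})|$, which proves (1).

The regular elements form an open subset of $\f L^\vee$ of full measure. The function $\#(\Fl^\xi\cap V)$ is locally constant on it, because $V(C)$ is open and closed in $\Fl(C)$. Part (2) now follows from (1) and Lemma \ref{LemBound}, by summing over balls as in the proof of Corollary \ref{CorLimit}.
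\end{proof}

\begin{exam}
Let $X$ be a Shimura curve with $\mathbf G_{\bb Q_p}=\mathrm{PGL}_2$ and $p$ odd, and take $\f L=p\,\f{sl}_2(\bb Z_p)$. The two zeros of $v_\xi$ lie in $\bb P^1(\bb Q_p)$ exactly when $\xi$ is split. The form $a^2+bc$ takes square values on a subset of $\bb Z_p^3$ of measure $1/2$. Hence $\nu(\bb P^1(\bb Q_p))=1/2$, and the other half of the mass lies on the points defined over quadratic extensions. This agrees with the classical picture for modular curves, where the Igusa components carry asymptotically half of the genus \cite{KM}.
\end{exam}

\begin{thebibliography}{SFFK23}

\bibitem[AS11]{AS} A. Abbes and T. Saito, \emph{Ramification and cleanliness}, Tohoku Math. J. 63 (2011).

\bibitem[Ax70]{Ax} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra 15 (1970).

\bibitem[Ber90]{Ber} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

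\bibitem[BM21]{BM} B. Bhatt and A. Mathew, \emph{The arc-topology}, Duke Math. J. 170 (2021).

\bibitem[BW16]{BW} M. Boyarchenko and J. Weinstein, \emph{Maximal varieties and the local Langlands correspondence for $GL(n)$}, J. Amer. Math. Soc. 29 (2016).

\bibitem[CS17]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

\bibitem[GL87]{GL} M. Green and R. Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. 90 (1987).

\bibitem[He24]{He} T. He, \emph{Perfectoidness via Sen theory and applications to Shimura varieties}, arXiv:2407.14488.

\bibitem[Hub96]{Hub} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[Hub01]{HubSwan} R. Huber, \emph{Swan representations associated with rigid analytic curves}, J. Reine Angew. Math. 537 (2001).

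\bibitem[IT20]{IT} N. Imai and T. Tsushima, \emph{Affinoids in the Lubin--Tate perfectoid space and simple supercuspidal representations I: tame case}, Int. Math. Res. Not. (2020).

\bibitem[Kat94]{Kato} K. Kato, \emph{Class field theory, $\mathscr D$-modules, and ramification on higher dimensional schemes I}, Amer. J. Math. 116 (1994).

\bibitem[KL85]{KL} N. Katz and G. Laumon, \emph{Transformation de Fourier et majoration de sommes exponentielles}, Publ. Math. IH\'ES 62 (1985).

\bibitem[KM85]{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton Univ. Press, 1985.

\bibitem[LP26]{LP} K.-W. Lan and L. Pan, \emph{Some vanishing results for the rational completed cohomology of Shimura varieties}, arXiv:2603.27932.

\bibitem[Lau87]{Lau} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

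\bibitem[L\"uc94]{Luck} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem[Pan22]{Pan} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).

\bibitem[Ram98]{Ram1} L. Ramero, \emph{On a class of \'etale analytic sheaves}, J. Algebraic Geom. 7 (1998).

\bibitem[Ram05]{Ram2} L. Ramero, \emph{Local monodromy in non-archimedean analytic geometry}, Publ. Math. IH\'ES 102 (2005).

\bibitem[RC22]{RC2} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem[RC26]{RC1} J. E. Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid analytic spaces}, J. Eur. Math. Soc. 28 (2026), 3385--3451. Statements are numbered as in the arXiv version.

\bibitem[SFFK23]{SFFK} W. Sawin, A. Forey, J. Fres\'an and E. Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023).

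\bibitem[Sch13]{Sch13} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013).

\bibitem[Sch15]{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Sen72]{Sen} S. Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent. Math. 17 (1972).

\bibitem[Wei16]{Wei} J. Weinstein, \emph{Semistable models for modular curves of arbitrary level}, Invent. Math. 205 (2016).

\bibitem[Wit24]{Wit} J. Witaszek, \emph{Relative semiampleness in mixed characteristic}, Duke Math. J. 173 (2024).

\end{thebibliography}

\end{document}
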